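\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\sw}{\mathsf w}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\gl}{\mathfrak{gl}}

\begin{document}

\title[Vafa--Witten invariants and the toroidal transfer matrix]
{Vertical Vafa--Witten invariants and the toroidal transfer matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
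We compute the vertical part of the refined $SU(r)$ Vafa--Witten partition
function of a surface with $p_g>0$, for every $r$. The answer is an elliptic
Vandermonde product evaluated at the roots of $r-1$ Bethe equations. It comes
from a spectral curve related to the Fock space transfer matrix of quantum toroidal $\gl_1$.

As a consequence we prove the rank three monopole conjecture of G\"ottsche and Kool.

We also show that in every rank the vertical partition function is a meromorphic
Jacobi form for a congruence subgroup.
\end{abstract}
\maketitle

\section{Introduction}

Vafa and Witten \cite{VW} predicted that the partition function of a twisted $SU(r)$
gauge theory on a four-manifold is a modular form. For a projective surface $S$, this
function was defined in \cite{TT} by localization on moduli spaces of Higgs pairs
$(E,\phi)$. A refinement with a parameter $y$ was given in \cite{T}. The fixed locus
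has a horizontal part, where $\phi=0$, and a vertical part, where $E$ splits into $r$
eigensheaves of rank one. If $p_g(S)>0$ and $r$ is prime, nothing else contributes \cite{T}.

Let $H_1(S,\Z)=0$ and $p_g(S)>0$, and write $K=K_S$, $\chi_S=\chi(\cO_S)$.
Building on \cite{GT}, Laarakker \cite{L1}, \cite{L2} showed that the vertical part is
\begin{equation}\label{Z}
\mathsf Z_{S,c_1}=A^{\chi_S}B^{K^2}
\sum_{\beta}\ \prod_{k=1}^{r-1}\SW(\beta_k)\prod_{1\le k\le l\le r-1}C_{kl}^{\beta_k\beta_l}.
\end{equation}
The sum is over $\beta\in H^2(S,\Z)^{r-1}$ with $\sum k\beta_k\equiv c_1$ modulo $r$, and $\SW$
is the Seiberg--Witten invariant. The series $A,B,C_{kl}$ in $q$ depend only on $r$ and $y$.
The series $A$ is known. The problem is to find $B$ and $C_{kl}$.

For $r=2$ the answer was predicted in \cite{VW}, refined in \cite{GK}, and recently proved
by Arbesfeld, Kool and Laarakker \cite{AKL}. They express \eqref{Z} through instanton sums and
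obtain symmetry and blow-up relations in every rank. For $r\ge3$ these relations
do not determine the series. On the basis of computer expansions, formulas were conjectured
for $r=3$ in \cite{GK}, and for $r=4,5$, $y=1$ in \cite{GKL}. To our knowledge no case with
$r\ge 3$ has been proved, and no formula has been proposed for general $r$.

\medskip

In this paper we solve the problem for all $r$. Let
$\theta(z)=(z;q^r)_\infty(q^r/z;q^r)_\infty$. For $1\le k\le r-1$, let $z_k$ be the power series
in $q$ with non-zero constant term which solves
\begin{equation}\label{BAE}
y^{k}\,\frac{\theta(y^{-r/2}z)\,\theta(y^{r/2}q^kz)}{\theta(y^{r/2}z)\,\theta(y^{-r/2}q^kz)}=1 .
\end{equation}
For $I\subset\{1,\dots,r-1\}$ put $\|I\|=\sum_{k\in I}k$. Let $w_0=y^{-r/2}$, let $w_k=z_k$ for $k\in I$,
and let $w_k=q^kz_k$ for the other $k$. Define
\begin{equation}\label{V}
V_I=q^{-\|I\|^2/2r}\prod_{k\in I}\bigl(-q^{k^2/2}y^{-k/2}z_k^{-k}\bigr)
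\prod_{0\le i<j\le r-1}\theta(w_j/w_i).
\end{equation}
Our main result, Theorem \ref{main}, says that for every $I$ and every $\ell\in\Z/r\Z$,
\begin{equation}\label{answer}
\Bigl(B\prod_{k\le l,\ k,l\in I}C_{kl}\Bigr)^{-1}
=\frac{\Theta_\ell(q,y)}{\eta(q)^r}\cdot\frac{V_I}{\sum_{\|J\|\equiv\ell}V_J}\,,
\end{equation}
where $\Theta_\ell$ are the theta functions of the lattice $A_{r-1}$. Taking $|I|\le2$, we obtain
$B$ and all $C_{kl}$. The conjecture of \cite{GK} on the monopole branch then reduces to the equation of
the Hesse cubic, see Corollary \ref{rank3}. We also deduce that \eqref{Z} is modular in every
rank, see Theorem \ref{modular}. We do not treat the horizontal part, so the full
$S$-duality conjecture is not proved here.

\medskip

The method has a parallel in the paper of Feigin, Jimbo and Mukhin \cite{FJM} on integrals of motion.
There, a commuting family is encoded in one transfer matrix of quantum toroidal $\gl_1$, a twisted
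trace over the Fock module. Its eigenvalues are sums over partitions, and cancellation of poles between the
terms gives the Bethe equations, see \cite{FJMM} and \cite[Proposition 5.1]{FJM}. The same family has a dual
description, in which the twisting parameter changes places with a parameter of the algebra.

Our construction resembles this scheme in a classical limit, with $q$ as the twisting parameter and $y$ as the parameter
of the algebra. From the instanton sum we build the same sum over partitions, and show that it has
no poles. It is the constant term in $z$ of a function $R(z,x)$, on which $q$ and $y$ act in the same way,
by shifts of $z$ and of $x$. Vafa--Witten theory needs the instanton sum near a resonance of the evaluation
parameters. There we solve $R=0$ for $x$ instead of $z$, and find that $R$ is a product of $r$ functions of rank one.
Equations \eqref{BAE} describe the points where two factors vanish together.

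Several ingredients come from gauge theory. Lemma \ref{box} is the basic step in the theory of
$qq$-characters \cite{N}. The curve $R=0$ is the Seiberg--Witten curve of the theory with adjoint matter.
Versions of Propositions \ref{transfer} and \ref{curve} appear in \cite{DP}, \cite{NO}, \cite{NP};
we include proofs in the form we need. The degeneration of this curve to genus one was found,
in four dimensions, in \cite{DW}. Degenerate Seiberg--Witten curves were used to compute Donaldson invariants
in \cite{GNY}. The passage from \eqref{Z} to instanton sums, Proposition \ref{blowup}, and the symmetry
expressed by Lemma \ref{H} are due to \cite{AKL}. We derive them again to fix conventions.

\medskip

Section \ref{sec:not} fixes notation and reduces the problem to derivatives of one function $F$.
In Section \ref{sec:T} we describe $F$ by means of the transfer matrix, and in Section \ref{sec:BA}
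we compute the derivatives. Formula \eqref{answer} is proved in Section \ref{sec:main}.
Ranks two and three are worked out in Section \ref{sec:GK}, and modularity in Section \ref{sec:mod}.
The Appendix contains an identity for the roots $z_k$.

\section{Notation}\label{sec:not}

\subsection{Theta functions}
Fix $r\ge2$. Indices $i,j$ run over $0,\dots,r-1$, and $k,l$ over $1,\dots,r-1$. We set
$[x]=x^{1/2}-x^{-1/2}$, $[n]_y=[y^n]/[y]$, and write $\binom rk_y$ for the corresponding
binomial coefficient. Further, $(z;q)_\infty=\prod_{n\ge0}(1-q^nz)$ and
$\eta=q^{1/24}(q;q)_\infty$. The function $\theta$ has nome $q^r$, so that
\begin{equation}\label{theta}
\theta(q^rz)=\theta(1/z)=-z^{-1}\theta(z).
\end{equation}
Finally,
\[
\Theta_\ell(q,y)=\sum_{m\in\Z^r,\ \sum m_i=\ell}
q^{\sum_{i<j}(m_i-m_j)^2/2r}\,y^{\sum_{i<j}(m_i-m_j)/2}.
\]
It depends only on $\ell$ modulo $r$. The substitution $m_i\mapsto-m_{r-1-i}$ gives $\Theta_\ell=\Theta_{-\ell}$.

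\subsection{The universal series}
We recall how the series in \eqref{Z} are defined. Let $S$ be a smooth projective surface with
$H^1(\cO_S)=0$, and let $\beta_1,\dots,\beta_{r-1}$ be any divisor classes. Put $L_0=\cO_S$ and
$L_k=L_{k-1}(-\beta_k)$. On the product of Hilbert schemes $S^{[n]}=\prod_iS^{[n_i]}$, with universal
ideals $\mathcal I_i$ and projection $\pi:S^{[n]}\times S\to S^{[n]}$, consider the classes
\[
N_{ij}=R\Gamma(L_i^{-1}\otimes L_j)\otimes\cO-R\mathcal Hom_\pi(\mathcal I_i\otimes L_i,\mathcal I_j\otimes L_j)
\]
of rank $n_i+n_j$. The class $N_{ii}$ is the tangent bundle of $S^{[n_i]}$. Set
\[
G_{S,\beta}=\sum_nq^{|n|}\int_{S^{[n]}}\prod_i\prod_{c\in N_{ii}}c\ \cdot
\prod_{i,j}\prod_{c\in N_{ij}}\frac{[e^cy^{i-j-1}]}{[e^c y^{i-j}]}\,,
\]
where $c$ runs over Chern roots. For $i=j+1$, the product $\prod[e^c]$ means
$c_{n_i+n_j}(N_{ij})\prod([e^c]/c)$.

We sum the vertical invariants over $c_2$ with the weight $q^{(\mathrm{vd}-\chi_S)/2r+rK^2/24}$, where
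$\mathrm{vd}=2rc_2-(r-1)c_1^2-(r^2-1)\chi_S$. An overall sign is ignored.
The following is proved in \cite{GT}, \cite{L1}, \cite{L2}; see also \cite{GKL}.

\begin{prop}
There are series $\bar A,\bar B,E_k,E_{kl}\in1+q\,\Q(y^{1/2})[[q]]$ such that
\begin{equation}\label{univ}
G_{S,\beta}=\bar A^{\chi_S}\bar B^{K^2}\prod_kE_k^{\beta_kK}\prod_{k\le l}E_{kl}^{\beta_k\beta_l}
\end{equation}
for all $S,\beta$. Formula \eqref{Z} holds with $B=q^{r/24}\bar B$,
\begin{equation}\label{lead}
C_{kk}=q^{-\frac{k(r-k)}{2r}}\binom rk_y^{-1}E_kE_{kk},\qquad
C_{kl}=q^{-\frac{k(r-l)}r}\frac{[l]_y[r-k]_y}{[l-k]_y[r]_y}E_{kl}\quad(k<l),
\end{equation}
and
$A^{-1}=\pm q^{r/2}[r]_y\prod_{n\ge1}(1-q^{rn})^{10}(1-q^{rn}y^r)(1-q^{rn}y^{-r})$.
\end{prop}

For $I\subset\{1,\dots,r-1\}$ we write $C_I=B\prod_{k\le l,\ k,l\in I}C_{kl}$.

\subsection{Instanton sums}
Let $t_1=e^{\ep_1}$, $t_2=e^{\ep_2}$, $\kappa=t_1t_2$ and $u_i=e^{a_i}$. Let
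$\nu=(\nu_0,\dots,\nu_{r-1})$ be a tuple of partitions. We identify the box $(b,c)$ of $\nu_i$
with the monomial $\chi=u_it_1^{b-1}t_2^{c-1}$. Put
\[
\sS_\nu=\sum_iu_i-(1-t_1)(1-t_2)\sum_{\chi\in\nu}\chi,\qquad
\sN_\nu=\frac{\sS_\emptyset^*\sS_\emptyset-\sS_\nu^*\sS_\nu}{(1-t_1)(1-t_2)},
\]
where $*$ inverts all variables. Then $\sN_\nu$ is the tangent character of the moduli space of framed sheaves.
It is a sum of $2r|\nu|$ non-trivial monomials, and $\sN_\nu^*=\kappa\sN_\nu$. The instanton sum is
\[
\cZ=\sum_\nu q^{|\nu|}\sw(\nu),\qquad \sw(\nu)=\prod_{s\in\sN_\nu}\frac{[s/y]}{[s]}.
\]
We write $\langle f\rangle=\cZ^{-1}\sum q^{|\nu|}\sw(\nu)f(\nu)$. Statements about regularity of such
series refer to each coefficient in $q$.

\begin{lem}\label{reg}
Let $g(\chi)$ be a product of ratios $[x'/\chi]/[x''/\chi]$, and let
$\cZ_g=\cZ\,\langle\prod_{\chi\in\nu}g(\chi)\rangle$. Then $\ep_1\ep_2\log\cZ_g$ is holomorphic near
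$\ep_1=\ep_2=0$, provided that the $u_i$ are distinct and differ from all $x''$.
\end{lem}
\begin{proof}
Expand in $u_j/u_i$ for $i<j$ and in $u_i/x''$. By localization, $\cZ_g$ becomes a generating series of
Euler characteristics on $\prod_i(\C^2)^{[n_i]}$. The classes involved are symmetric and exterior algebras of the
tautological bundles, of the complexes $R\mathcal Hom_\pi(\cO/\mathcal I_i,\cO/\mathcal I_j)$, and of their duals.
These are multiplicative for subschemes with disjoint supports. Hence their direct images on the symmetric
powers of $\C^2$ form a factorizable sequence. By \cite[Lemma 5.3.4]{O}, $\cZ_g$ is the plethystic exponential
of $\mathcal G/(1-t_1)(1-t_2)$, where the coefficients of $\mathcal G$ are Laurent polynomials in $t_1,t_2$.

Multiply the coefficient of $q^n$ in $\log\cZ_g$ by $(1-t_1^{n!})(1-t_2^{n!})$. We get a rational
function whose expansion has Laurent polynomial coefficients in $t_1,t_2$. So its denominator has no factor depending on
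$t_1,t_2$ alone. The other factors do not vanish at the points in question.
\end{proof}

Define $\mu$ by $e^\mu=y\kappa^{1/2}$. Since $\cZ$ is symmetric in $t_1,t_2$, we can write
\[
\ep_1\ep_2\log\cZ=F(a,\mu)+(\ep_1+\ep_2)H(a,\mu)+O(\ep^2).
\]
Only the differences of the $a_i$ matter. We use the coordinates $\mu$ and
\[
\delta_k=a_k-a_{k-1}+\mu .
\]
We call the locus $\delta=0$ the \emph{resonance}. The symbols $F_{kl}$, $F_{k\mu}$, $H_k$ denote
$\partial_{\delta_k}\partial_{\delta_l}F$, $\partial_{\delta_k}\partial_\mu F$, $\partial_{\delta_k}H$
at $\delta=0$, $e^\mu=y$.

The sum $\cZ$ is symmetric in the $u_i$ and invariant under inversion of all of $t_1,t_2,u_i,y$.
It is even in $\mu$, because $\sN_\nu^*=\kappa\sN_\nu$. Taking $a_i\mapsto-a_{r-1-i}$, we see that
\begin{equation}\label{parity}
\text{the map $\delta_k\mapsto\delta_{r-k}$ preserves $F$ and changes the sign of $H$.}
\end{equation}

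\begin{lem}\label{toric}
We have
\[
\log E_{kl}=F_{kl}\quad(k<l),\qquad
\log(E_kE_{kk})=-\frac12\Bigl(F_{k\mu}+\sum_{l\ne k}F_{kl}\Bigr)-H_k .
\]
\end{lem}
\begin{proof}
Let $S$ be toric. By localization, $G_{S,\beta}$ is the non-equivariant limit of a product of sums $\cZ$, one for each
fixed point of $S$. Here $t_1,t_2$ are the cotangent weights, and $u_i$ is the weight of $L_iy^{-i}$.
Thus $\ep_1+\ep_2$, $\mu-\log y$ and $\delta_k$ are the restrictions of $K$, $K/2$ and $K/2-\beta_k$. Localization on $S$ gives
\[
\log G_{S,\beta}=\int_S\Bigl(\frac12\sum_{k,l}F_{kl}\delta_k\delta_l
+\sum_k\bigl(\tfrac12F_{k\mu}+H_k\bigr)\delta_kK\Bigr)+\cdots,
\]
where the dots are a combination of $K^2$ and $\chi_S$. The exponents in \eqref{univ} are
linearly independent on toric pairs $(S,\beta)$. It remains to compare coefficients.
\end{proof}

\section{The transfer matrix}\label{sec:T}

\subsection{The function $Y$}
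Set
\[
Y_\nu(x)=\prod_i[x/u_i]\prod_{\chi\in\nu}\frac{[x/t_1\chi][x/t_2\chi]}{[x/\chi][x/\kappa\chi]}.
\]
This is the product of $[x/s]$ over $s\in\sS_\nu$. For generic parameters it has simple zeros at the addable boxes,
and simple poles at $\kappa$ times the removable boxes.

\begin{lem}\label{fact}
The limit $Y(x)=\lim_{\ep\to0}\langle Y_\nu(x)\rangle$ exists. For $x_1,\dots,x_p$ different from the $u_i$, the series
$\langle\prod_cY_\nu(x_c)^{\pm1}\rangle$ is holomorphic at $\ep=0$ and equals $\prod_cY(x_c)^{\pm1}$ there.
\end{lem}
\begin{proof}
In the ratio of four brackets occurring in $Y_\nu(x_c)$, replace the explicit $t_1,t_2$ by new variables $e^{\gamma_c},e^{\gamma'_c}$.
The ratio equals $1$ if $\gamma_c\gamma_c'=0$. By Lemma \ref{reg}, $\ep_1\ep_2\log(\cZ_g/\cZ)$ is
$\sum_c\gamma_c\gamma'_cf_c$, plus terms divisible by two of the products $\gamma_c\gamma'_c$. Here $f_c$ is the
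holomorphic function obtained from the $c$-th insertion alone. Put $\gamma_c=\ep_1$, $\gamma_c'=\ep_2$ and divide
by $\ep_1\ep_2$. This shows that the limit exists and is multiplicative. Multiplicativity applied to $Y_\nu Y_\nu^{-1}=1$
identifies the limit of $\langle Y_\nu^{-1}\rangle$.
\end{proof}

The coefficients of $Y(x)/\prod[x/u_i]$ are rational in $x$, with poles only at the $u_i$, and are bounded at $0$ and $\infty$.
Until Proposition \ref{curve}, we assume that the points $u_iy^n$, $n\in\Z$, are pairwise distinct.

\begin{lem}\label{box}
The series $Y(x)+q\,Y(xy)Y(x/y)/Y(x)$ is regular at $x=u_i$.
\end{lem}
\begin{proof}
Let $\nu^+$ be obtained from $\nu$ by adding a box $\chi$. Then $\sN_{\nu^+}-\sN_\nu$ is the value at $x=\chi$ of
$x\sS_\nu^*+\sS_{\nu^+}/\kappa x$. This expression contains $x/\chi-\chi/x$, which cancels at $x=\chi$, while
$[x/\chi]/[\chi/x]=-1$. Therefore
\[
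\frac{\sw(\nu^+)}{\sw(\nu)}=-\lim_{x\to\chi}\frac{Y_\nu(x/y)\,Y_{\nu^+}(\kappa xy)}{Y_\nu(x)\,Y_{\nu^+}(\kappa x)} .
\]
Also $Y_{\nu^+}(\kappa\chi y)=c\,Y_\nu(\kappa\chi y)$, with $c=[t_1y][t_2y]/[y][\kappa y]$. Hence in
\[
\bigl\langle Y_\nu(\kappa x)+c\,q\,Y_\nu(\kappa xy)Y_\nu(x/y)/Y_\nu(x)\bigr\rangle
\]
the residue at $\chi$ of the first term for $\nu^+$ cancels that of the second term for $\nu$. So for small $\ep$
there are no poles inside a small fixed circle around $u_i$. Let $\ep\to0$ on this circle and use Lemma \ref{fact}.
\end{proof}

\subsection{The trace over the Fock space}
Write $Y_n=Y(xy^n)$ and define
\begin{equation}\label{Rprod}
R(z,x)=Y_0\prod_{n\ge0}\Bigl(1-zq^n\frac{Y_{n+1}}{Y_n}\Bigr)\prod_{n\ge1}\Bigl(1-\frac{q^n}{z}\frac{Y_{-n}}{Y_{1-n}}\Bigr).
\end{equation}
Let $T(x)$ be the coefficient of $z^0$. Labeling its terms by Frobenius coordinates, we get
\[
T(x)=Y(x)\sum_{\lambda}\prod_{(b,c)\in\lambda}\mathfrak a(xy^{b-c}),\qquad
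\mathfrak a(x)=q\,\frac{Y(xy)Y(x/y)}{Y(x)^2},
\]
where $\lambda$ runs over all partitions. This is the eigenvalue formula of \cite[Proposition 5.1]{FJM} with
$p=q$, $(q_1,q_2,q_3)=(y,1,y^{-1})$, and $Y(u)$ in place of $\varphi(u)Q(q_2^{-1}u)/Q(u)$.

\begin{prop}\label{transfer}
We have $T(x)=c\prod_i[x/v_i]$ for some power series $c=1+O(q)$ and $v_i=u_i+O(q)$. Moreover,
\begin{equation}\label{Rsum}
R(z,x)=\sum_{n\in\Z}(-z)^nq^{n(n-1)/2}\,T(xy^n).
\end{equation}
\end{prop}
\begin{proof}
Formula \eqref{Rprod} gives
\begin{equation}\label{Rper}
R(qz,yx)=-z^{-1}R(z,x),
\end{equation}
which is equivalent to \eqref{Rsum}. The factors of \eqref{Rprod} containing $Y_0$ multiply to
\[
Y_0+qY_1Y_{-1}/Y_0-zY_1-qz^{-1}Y_{-1}.
\]
By Lemma \ref{box}, $R$ is regular at $x=u_i$. By \eqref{Rper}, it is regular at all $u_iy^n$. The behavior at $0$ and $\infty$
shows that $x^{r/2}T(x)$ is a polynomial of degree $r$. At $q=0$ we have $T=\prod[x/u_i]$.
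\end{proof}

\subsection{The spectral curve}
Now let $v_i$ be arbitrary distinct non-zero numbers, and define $R$ by \eqref{Rsum} with $T=\prod[x/v_i]$.
Then $R$ is a convergent series in $z$ and $q/z$ with constant term $T$. So it has a root $x=e^{\xi_i(z)}$ near $v_i$,
holomorphic for small $z$ and $q/z$. Let $\Av$ denote the mean value over the circle $|z|=|q|^{1/2}$. We have
$\Av\xi_i=\log v_i+O(q)$. Hence for small $q$ and any distinct $u_i$, the equations
\begin{equation}\label{Aper}
\Av\xi_i=a_i
\end{equation}
determine $v_i=u_i+O(q)$ as holomorphic functions of $q,a$ and $\mu=\log y$. The solution is also unique among formal series.

\begin{prop}\label{curve}
Let the $u_i$ be distinct and let $v_i$ be given by \eqref{Aper}. Then $F$ converges for small $q$, and
\begin{equation}\label{Matone}
q\,\partial_qF=\frac12\sum_i\bigl(a_i^2-\Av\xi_i^2\bigr).
\end{equation}
\end{prop}
\begin{proof}
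The coefficients of both sides are holomorphic in $(a,\mu)$, so we may take these generic.
Let $\oint_i$ be the integral over a small circle around $u_i$, divided by $2\pi\ii$, and let $\xi=\log x$. By the definition of $Y_\nu$,
\[
\oint_i\xi\,d\log Y_\nu=a_i,\qquad \oint_i\xi^2\,d\log Y_\nu=a_i^2-2\ep_1\ep_2|\nu_i|.
\]
By Lemma \ref{fact} for $Y_\nu(x')/Y_\nu(x)$, the average $\langle d\log Y_\nu\rangle$ tends to $d\log Y$.
Also $\ep_1\ep_2\langle|\nu|\rangle$ tends to $q\partial_qF$.

Take $R$ from \eqref{Rprod}. As formal series in $z$ and $q/z$, we have $\xi_i(z)^p=\oint_i\xi^p\,d\log R$.
The logarithm of each factor of \eqref{Rprod} other than $Y_0$ has no term of degree zero in $z$. Hence
$\Av\xi_i^p=\oint_i\xi^p\,d\log Y$. The case $p=1$ shows that the $v_i$ of Proposition \ref{transfer} solve \eqref{Aper}.
The case $p=2$ gives \eqref{Matone}.
\end{proof}

\section{Bethe ansatz at the resonance}\label{sec:BA}

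\subsection{The Bethe roots}
For $n\in\Z$ set
\[
g_n(z)=y^{n/2}\theta(y^{-r/2}z)\theta(y^{r/2}q^nz)-y^{-n/2}\theta(y^{r/2}z)\theta(y^{-r/2}q^nz).
\]
Equation \eqref{BAE} reads $g_k(z)=0$. At $q=0$ we have $g_k=[y^k]+[y^{r-k}]z$. So the root
\begin{equation}\label{z0}
z_k=-[k]_y/[r-k]_y+O(q)
\end{equation}
exists, is unique and converges. Dividing $g_k$ by $[y]$, we see that it is regular at $y=1$. We put
\begin{equation}\label{rho}
z_k'=q^kz_k,\qquad
\rho_k=y^{-k/2}\frac{\theta(y^{r/2}z_k)}{\theta(y^{r/2}z'_k)}=y^{k/2}\frac{\theta(y^{-r/2}z_k)}{\theta(y^{-r/2}z'_k)}.
\end{equation}

From \eqref{theta} we obtain
\begin{equation}\label{grel}
g_n(q^rz)=q^{-n}z^{-2}g_n(z),\quad g_n(z)=-q^nz\,g_{n+r}(z),\quad g_k(z)=z\,g_{r-k}(q^kz).
\end{equation}
The first relation shows that $g_k(z)=c_k\,\theta(z/z_k)\theta(q^kz_kz)$, with $c_k$ independent of $z$. Substituting this into the
third and comparing zeros, we get
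\begin{equation}\label{gfac}
z_kz_{r-k}=1,\qquad c_k=-z_kc_{r-k},\qquad g_k(z)=c_k\,\theta(z/z_k)\,\theta(z'_{r-k}/z).
\end{equation}

\subsection{Factorization}
In the rest of this section $y=e^\mu$ is close to a fixed real number greater than $1$, and $q$ is small. Then the $z_k$ are distinct
and lie near the negative real axis. Let
\[
X(z)=\frac{\theta(y^{-r/2}z)}{\theta(y^{r/2}z)},\qquad \cA=\{z:\ |q|^{1/2}\le|z|\le|q|^{-1/2}\}.
\]

\begin{lem}\label{split}
For $u_i=y^{-i}$, the roots of $R(z,x)$ are $x_i(z)=y^{-i}X(q^iz)$. Over $\cA$ they are distinct, except that $x_0-x_k$ has a
simple zero at $z_k$.
\end{lem}
\begin{proof}
Consider
\[
\prod_i\Bigl((y^ix)^{1/2}\theta(y^{r/2}q^iz)-(y^ix)^{-1/2}\theta(y^{-r/2}q^iz)\Bigr).
\]
By \eqref{theta} it satisfies \eqref{Rper}. So it has the form \eqref{Rsum}, with $T=\prod[y^ix]+O(q)$. Its roots are the $x_i(z)$.
Since $\Av\log X(q^iz)=0$, they satisfy \eqref{Aper}. Hence this product is proportional to $R$.

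For $i<j$, the equation $x_i=x_j$ reads $g_{j-i}(q^iz)=0$. By \eqref{gfac}, its solutions modulo $q^{r\Z}$ are
$q^{-i}z_{j-i}$ and $q^{-j}z_{r-j+i}$. One of them lies in $\cA$ only if $i=0$, and it is then $z_j$.
\end{proof}

\subsection{The second derivatives}
We write $f\doteq g$ if $f/g$ is a power of $q$ times a function of $y$.

\begin{prop}\label{second}
For $k\ne l$ we have
\[
e^{F_{kl}}\doteq\frac{\theta(z_k'/z_l)\,\theta(z_l'/z_k)}{\theta(z_k/z_l)\,\theta(z_l'/z_k')},
\qquad\text{and for all $k$,}\qquad e^{F_{k\mu}}\doteq\rho_k^{\,r}z_k^{-k}.
\]
\end{prop}
\begin{proof}
Put $z=e^\zeta$, $q=e^L$ and $b_i=a_i+i\mu$, so that $\delta_k=b_k-b_{k-1}$. We take the $b_i$ small and use
$L,b,\mu$ as independent parameters.

\emph{Step 1: the sheets.}
Choose small disjoint discs $D_k$ around the $z_k$. By Lemma \ref{split}, the root $x_k$ deforms holomorphically over
$\cA\setminus D_k$, and $x_0$ over $\cA\setminus\bigcup D_k$. Put $\phi_i(\zeta)=\log(y^ix_i)$. The coefficients
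of $x^{\pm r/2}$ in $R$ have just one zero in $\cA$, the simple zero $z=y^{\mp r/2}$, for all $L$ and $b$. Hence $\phi_0-\log X$ is holomorphic on
its sheet, and so are the derivatives of $\phi_0$ in $L$ and $b$.

The mean of $\phi_i$ on the inner circle is $b_i$. By \eqref{Rper}, for $\zeta$ near the outer circle,
\begin{equation}\label{glue}
\phi_i(\zeta+L)=\phi_{i+1}(\zeta),\qquad\text{where }\ \phi_r=\phi_0+r\mu .
\end{equation}
So the integral of $\phi_k\,d\zeta/2\pi\ii$ over $\partial D_k$ is $-\delta_k$. Let
\[
h_k=\log(x_0/x_k)=\phi_0-\phi_k+k\mu.
\]
The functions $\phi_0+\phi_k$ and $h_k^2$ are symmetric in the two roots, so they extend holomorphically to $D_k$.
In particular, the integral of $h_k\,d\zeta/2\pi\ii$ over $\partial D_k$ is $2\delta_k$.

We can write $h_k=f(\zeta)\sqrt{(\zeta-e_k)^2-d_k}$, where $f$ is holomorphic and invertible on $D_k$. Then
$4\delta_k=-d_k(f(e_k)+O(d_k))$. Thus if $\delta_k=0$, then $d_k=0$, both $\phi_0$ and $\phi_k$ extend to $D_k$, and $h_k$ has a simple zero at $e_k$.

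\emph{Step 2: a bilinear relation.}
The periods of $\phi_i\,d\zeta$ over the boundary circles do not depend on $L$. So $\partial_L\phi_i\,d\zeta=dP_i$ for a single-valued holomorphic
function $P_i$ on the $i$-th sheet. The sum $P_0+P_k$ extends to $D_k$.

We can choose the constant in $P_k$ so that
\begin{equation}\label{odd}
P_0-P_k=\psi_kh_k\ \text{ on }\partial D_k,\qquad\text{with $\psi_k$ holomorphic on $D_k$.}
\end{equation}
Indeed, $h_k\partial_Lh_k$ is holomorphic on $D_k$. If $d_k\ne0$, then $\partial_Lh_k\,d\zeta$ is an odd holomorphic
differential on the double cover of $D_k$ defined by $h_k$. This cover is an annulus and the period vanishes, so there is an odd primitive.
If $d_k=0$, the differential has at most a simple pole and no residue, and we take the primitive vanishing at $e_k$.

Differentiating \eqref{glue} in $L$ and integrating in $\zeta$, we find constants $n_i$ with
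\begin{equation}\label{jump}
P_{i+1}(\zeta)=P_i(\zeta+L)+\phi_i(\zeta+L)-n_i,\qquad P_r=P_0 .
\end{equation}
Fix $j$ and let $\omega_i=\partial\phi_i/\partial b_j$. On $\partial D_k$,
\[
2(P_0\omega_0+P_k\omega_k)=(P_0+P_k)(\omega_0+\omega_k)+\tfrac12\psi_k\,\partial_{b_j}(h_k^2),
\]
and the right-hand side extends to $D_k$. Apply Cauchy's theorem to $P_i\omega_i\,d\zeta$ on each sheet and add up. The discs contribute nothing.
By \eqref{glue} and \eqref{jump}, the remaining circles give $\sum_i\Av\bigl((\phi_i-n_i)\omega_i\bigr)=0$.
Now $\Av\omega_i$ is $1$ for $i=j$ and $0$ otherwise. Also, \eqref{Matone} is unchanged if $(a_i,\xi_i)$ is replaced by $(b_i,\phi_i)$. Therefore
\begin{equation}\label{nj}
n_j=b_j-\partial_{b_j}\partial_LF .
\end{equation}

\emph{Step 3: the period through a node.}
Let $b_{r-1}=0$, so that $\partial_{\delta_k}=-\sum_{i<k}\partial_{b_i}$. Fix $\zeta_*$ near the outer circle.
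On the locus $\delta_k=0$ define
\[
\Pi_k=\int_{e_k}^{\zeta_*+L}\phi_0\,d\zeta+\sum_{0<i<k}\int_{\zeta_*}^{\zeta_*+L}\phi_i\,d\zeta
+\int_{\zeta_*}^{e_k}\phi_k\,d\zeta-k\mu e_k .
\]
The paths avoid the other discs and the segment between $y^{-r/2}$ and $y^{r/2}$. Since $h_k(e_k)=0$, we may keep $e_k$ fixed when
differentiating $\Pi_k$. By \eqref{odd} we have $P_0(e_k)=P_k(e_k)$. So \eqref{jump} gives $\partial_L\Pi_k=\sum_{i<k}n_i$.
By \eqref{nj}, on the locus $\delta_k=0$,
\begin{equation}\label{const}
\Pi_k-L\sum_{i<k}b_i-\partial_{\delta_k}F\quad\text{does not depend on }L.
\end{equation}
This locus allows differentiation in $\mu$ and in $\delta_l$ for $l\ne k$. Hence, at $\delta=0$,
\[
e^{F_{kl}}\doteq\exp(\partial_{\delta_l}\Pi_k),\qquad e^{F_{k\mu}}\doteq\exp(\partial_\mu\Pi_k).
\]

\emph{Step 4: evaluation.}
Let $\delta=0$. By \eqref{glue}, $\partial_{\delta_l}\phi_i(\zeta)=\Omega(q^iz)$ for a single function $\Omega$ with $\Omega(q^rz)=\Omega(z)$.
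For each $k$, the functions $\partial_{\delta_l}(\phi_0+\phi_k)$ and $h_k\partial_{\delta_l}h_k$ are holomorphic on $D_k$.
So $\Omega$ has at most simple poles, at the points $z_k,z_k'$. By Step 1, the only non-zero residues of $\Omega\,d\zeta$ are $1$ at
$z_l$ and $-1$ at $z'_l$. Its mean over $|z|=|q|^{r-1/2}$ is zero. These conditions give
\[
\Omega\,d\zeta=d\log\frac{\theta(z/z_l)}{\theta(z/z_l')}.
\]
The derivative $\partial_{\delta_l}\Pi_k$ is the integral of this form from $z_k$ to $z_k'$. Together with \eqref{theta}, this proves the first formula.

At $\delta=0$ we have $\Pi_k=\int_{z_k}^{z_k'}\log X\,d\zeta-k\mu\log z_k$, and
\[
\partial_\mu\log X=-\frac r2\,\partial_\zeta\log\bigl(\theta(y^{r/2}z)\theta(y^{-r/2}z)\bigr).
\]
The second formula now follows from \eqref{rho}.
\end{proof}

\section{The vertical partition function}\label{sec:main}

\subsection{The blow-up relations}
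Let $\widehat\cZ_\ell$ be the analog of $\cZ$ for framed sheaves on the blown up plane with first Chern class $\ell C$,
where $C$ is the exceptional curve. Explicitly,
\[
\widehat\cZ_\ell=\sum_{m\in\Z^r,\ \sum m_i=\ell}q^{\sum_{i<j}(m_i-m_j)^2/2r}\;\sw_m\,\cZ'_m\,\cZ''_m .
\]
Here $\cZ_m',\cZ_m''$ are the sums $\cZ$ at the two fixed points of $C$, with $u_i$ replaced by the weight of $u_i\cO(m_iC)$.
The factor $\sw_m$ is $\prod[s/y]/[s]$ over the tangent weights at $\bigoplus\cO(m_iC)$. For each ordered pair $(i,j)$ there are
$(m_i-m_j)(m_i-m_j+1)/2$ such weights, each equal to $u_j/u_i$ times a monomial in $t_1,t_2$.
The blow-up formula of Kuhn, Leigh and Tanaka \cite{KLT} for framed sheaves states that
\begin{equation}\label{KLT}
\widehat\cZ_\ell=(q;q)_\infty^{-r}\,\Theta_\ell(q,y)\,\cZ .
\end{equation}

\begin{prop}\label{blowup}
For every $\ell$ we have $\sum_{\|I\|\equiv\ell}C_I^{-1}=\Theta_\ell/\eta^r$.
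\end{prop}
\begin{proof}
Divide \eqref{KLT} by $\cZ$, put $u_i=y^{-i}$ and let $\ep\to0$. Write $p_k=m_{k-1}-m_k$, so that $\ell\equiv\sum kp_k$.
Let $\widehat S$ be the blow-up of a toric surface $S$ at a fixed point. As in the proof of Lemma \ref{toric},
$\cZ_m'\cZ_m''/\cZ$ tends to $G_{\widehat S,(p_kC)}/G_{S,0}$. By \eqref{univ} this is
$(\bar B\prod E_k^{p_k}\prod E_{kl}^{p_kp_l})^{-1}$. Further,
\[
\sw_m\to\prod_{i<j}\Bigl(\frac{[j-i+1]_y}{[j-i]_y}\Bigr)^{n(n+1)/2}\Bigl(\frac{[j-i-1]_y}{[j-i]_y}\Bigr)^{n(n-1)/2},
\qquad n=p_{i+1}+\dots+p_j .
\]
The factors with $j=i+1$ kill this product unless $p$ is the indicator function of a subset $I$. In that case it telescopes to
\[
\prod_{k\in I}\binom rk_y\prod_{k<l,\ k,l\in I}\frac{[l-k]_y[r]_y}{[l]_y[r-k]_y}.
\]
The exponent of $q$ is $\sum_{k\in I}k(r-k)/2r+\sum_{k<l,\,k,l\in I}k(r-l)/r$. By \eqref{lead}, the term is $q^{r/24}C_I^{-1}$.
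\end{proof}

\begin{lem}\label{H}
We have $H_k=0$ for all $k$.
\end{lem}
\begin{proof}
Let $H_I=\sum_{k\in I}H_k$. By Lemma \ref{toric}, \eqref{lead} and \eqref{parity}, we have $C_I^{-1}=M_Ie^{H_I}$, where the reflection
$k\mapsto r-k$ preserves $M_I$ and changes the sign of $H_I$. Since $\Theta_\ell=\Theta_{-\ell}$, Proposition \ref{blowup} gives
\[
\sum_{\|I\|\equiv\ell}M_I\sinh H_I=0,\qquad \ell=1,\dots,r-1 .
\]
The order of $M_I/M_\emptyset$ in $q$ is half the squared length of $\sum_{k\in I}\varpi_k$, where $\varpi_k$ are the fundamental weights
of $A_{r-1}$. The minuscule weight $\varpi_\ell$ is the unique shortest dominant weight in its class modulo the root lattice. So the term $I=\{\ell\}$
has strictly smaller order than the others. Thus, if all $H_k$ are divisible by $q^n$, then they are all divisible by $q^{n+1}$.
They are divisible by $q$, so they vanish.
\end{proof}

\subsection{The formula}

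\begin{thm}\label{main}
For every $r\ge2$ we have
\begin{align}
C_{kl}&=q^{-k(r-l)/r}\,\frac{\theta(z_k'/z_l)\,\theta(z_l'/z_k)}{\theta(z_k/z_l)\,\theta(z_l'/z_k')}\qquad(k<l),\label{Ckl}\\
C_{kk}^{-1}&=-q^{k(r-k)/2r-k(k-1)/2}\,\rho_k\,z_k^{-k}\prod_{l\ne k}\frac{\theta(z_l'/z_k)}{\theta(z_l'/z_k')},\label{Ckk}
\end{align}
and \eqref{answer} holds for all $I$ and $\ell$.
\end{thm}
\begin{proof}
By Lemma \ref{toric} and Proposition \ref{second}, \eqref{Ckl} holds in the sense of $\doteq$. At $q=0$ the ratio of theta functions is
$(1-z_k/z_l)^{-1}$. By \eqref{z0} and the identity $[l]_y[r-k]_y-[k]_y[r-l]_y=[l-k]_y[r]_y$, this agrees with \eqref{lead}.

Next, Lemmas \ref{toric}, \ref{H} and Proposition \ref{second} give
\[
C_{kk}^{-2}\doteq\rho_k^{\,r}z_k^{-k}\prod_{l\ne k}\frac{\theta(z_k'/z_l)\,\theta(z_l'/z_k)}{\theta(z_k/z_l)\,\theta(z_l'/z_k')}
\doteq\Bigl(\rho_kz_k^{-k}\prod_{l\ne k}\frac{\theta(z_l'/z_k)}{\theta(z_l'/z_k')}\Bigr)^2 .
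\]
In the second step we eliminated $\rho_k^{\,r-2}$ by Proposition \ref{identity}. At $q=0$ we have $\rho_k=[r]_y/[r-k]_y$. For $l<k$, the
leading term of $1/\theta(z_l'/z_k')$ is $-q^{k-l}z_k/z_l$. The other theta functions in the product tend to $1$. So the right-hand side of
\eqref{Ckk} begins with
\[
q^{k(r-k)/2r}\,\frac{[r]_y}{[k]_y}\prod_{l<k}\frac{[r-l]_y}{[l]_y}=q^{k(r-k)/2r}\binom rk_y,
\]
again in agreement with \eqref{lead}. All coefficients are rational in $y^{1/2}$, so \eqref{Ckl} and \eqref{Ckk} hold identically in $y$.

Each factor of \eqref{V} depends on whether at most two given indices belong to $I$, once $\|I\|^2$ is expanded. By \eqref{theta},
$V_{\{k\}}/V_\emptyset$ is the right-hand side of \eqref{Ckk}, and $V_{\{k\}}V_{\{l\}}/V_{\{k,l\}}V_\emptyset$ is that of \eqref{Ckl}.
Hence $C_IV_I$ does not depend on $I$. Its value is given by Proposition \ref{blowup}.
\end{proof}

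\noindent{\it Example.}
The independence of \eqref{answer} of $\ell$ is a useful check. Let $r=4$ and $y=1$. Then $z_2=-1$ and
$z_1=z_3^{-1}=-\frac13-\frac{16}{27}q+\cdots$. For $\ell=0,1,2$, the sums $\sum_{\|J\|\equiv\ell}V_J$ are
\[
1+\tfrac{80}9q+\cdots,\qquad 4q^{3/8}\bigl(1-\tfrac19q+\cdots\bigr),\qquad 6q^{1/2}\bigl(1-\tfrac{16}9q+\cdots\bigr).
\]
The series $\Theta_\ell$ begin with $1+12q$, $4q^{3/8}(1+3q)$ and $6q^{1/2}(1+\frac43q)$. In each case the quotient is $1-\frac{28}9q+\cdots$.

\section{Comparison with \cite{GK}}\label{sec:GK}

\subsection{Rank two}
Here $z_1=-1$, $V_\emptyset=\theta(-qy)$ and $V_{\{1\}}=q^{1/4}y^{-1/2}\theta(-y)$. By the triple product identity,
$B=\eta^2/\Theta_0$ and $C_{11}=\Theta_0/\Theta_1$. This is the formula of \cite{VW}, \cite{GK}, proved in \cite{AKL}.

\subsection{Rank three}
Let $r=3$ and $W(y)=\Theta_0(q,y)/\Theta_1(q,y)$. Let $W_\pm$ be the roots of
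\[
\omega^2-\bigl(W(y)^2+3W(y)W(1)\bigr)\,\omega+W(y)+3W(1)=0,
\]
where $W_-$ is the root vanishing at $q=0$. The following is the rank three monopole conjecture of \cite{GK}.

\begin{cor}\label{rank3}
For $r=3$,
\[
\mathsf Z_{S,c_1}=A^{\chi_S}\Bigl(\frac{\Theta_1}{\eta^3}\Bigr)^{-K^2}
\sum_{\beta_1-\beta_2\equiv c_1}\SW(\beta_1)\SW(\beta_2)\,W_+^{\beta_1\beta_2}\,W_-^{(K-\beta_1)(K-\beta_2)}.
\]
\end{cor}
\begin{proof}
By Proposition \ref{blowup}, $BC_{11}=BC_{22}=\eta^3/\Theta_1$. Seiberg--Witten basic classes satisfy $\beta^2=\beta K$. So the stated formula holds
with $\omega_-=C_{11}^{-1}$ and $\omega_+=C_{11}C_{12}$ in place of $W_\pm$. The same proposition gives $\omega_+^{-1}+\omega_-^{-1}=W(y)$.
It remains to show that $\omega_+\omega_-=W(y)+3W(1)$.

Put $w=z_1^2=z_1/z_2$ and
\[
f_0=\theta(w),\qquad f_1=q^{-1/3}w^{1/3}\theta(qw),\qquad f_2=q^{-1/3}w^{2/3}\theta(q^2w).
\]
Proposition \ref{identity} reads $-z_1\rho_1=\theta(w)/\theta(q^2w)$. So Theorem \ref{main} gives $C_{12}=f_1^2/f_0f_2$ and
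$\omega_-=f_0f_1/f_2^2$, whence $\omega_+=f_1f_2/f_0^2$. Therefore
\[
\omega_+\omega_--W(y)=\frac{f_1^3-f_0^3-f_2^3}{f_0f_1f_2}.
\]
Regard $w$ as a free variable. The numerator and the denominator are holomorphic on $\C^\times$ and satisfy $f(qw)=-qw^{-1}f(w)$.
So their ratio is constant, and we find it from the coefficients of $w^1$.

In the denominator this coefficient is $q^{-2/3}/(q;q)_\infty$. The coefficient of $w^n$ in $(q^3;q^3)_\infty^3\theta(w)^3$ is
$(-1)^nq^{n(n-3)/2}\Theta_n(q^3,1)$. So in the numerator we get
$q^{-1}\bigl(\Theta_0(q^3,1)+2\Theta_1(q^3,1)\bigr)/(q^3;q^3)_\infty^3$. By \cite{BBG},
\[
\Theta_0(q^3,1)+2\Theta_1(q^3,1)=\Theta_0(q,1),\qquad \Theta_1(q,1)=3q^{1/3}\frac{(q^3;q^3)^3_\infty}{(q;q)_\infty}.
\]
Hence the ratio is $3W(1)$.
\end{proof}

For $r=4,5$, Theorem \ref{main} turns the conjectures of \cite{GKL} on the vertical part into identities between explicit algebraic functions on
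modular curves. We have not carried out the conversion to the continued fractions used there.

\section{Modularity}\label{sec:mod}

Write $q=e^{2\pi\ii\tau}$ and $y=e^{2\pi\ii\sigma}$. The roots $z_k$ are in general two-valued in $(\tau,\sigma)$. We show that the
branching disappears in \eqref{Z}. Below, modular and Jacobi forms are allowed to have a multiplier.

\begin{thm}\label{modular}
For every $r$ there is a congruence subgroup $\Gamma\subset SL_2(\Z)$ with the following property. For all $S$ and $c_1$ as in \eqref{Z},
$[y]^{-\chi_S}\mathsf Z_{S,c_1}$ is the expansion of a meromorphic Jacobi form for $\Gamma\ltimes(2\Z)^2$ of
\[
\text{weight }\ \frac{K^2}2-5\chi_S\qquad\text{and index }\ -\frac r2\chi_S-\frac{r(r^2-1)}{24}K^2 .
\]
At $y=1$, $\mathsf Z_{S,c_1}$ is a meromorphic modular form for $\Gamma$ of weight $-e(S)/2$.
\end{thm}
\begin{proof}
The functions $A/[y]$ and $\Theta_\ell/\eta^r$ are Jacobi forms of weights $-5$ and $-1/2$, and of indices $-r/2$ and $r(r^2-1)/24$.
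Under a blow-up, each basic class $\beta$ is replaced by $\beta$ and $\beta+C$, with the same invariant. By Proposition \ref{blowup}, \eqref{Z} is then multiplied
by some $\Theta_\ell/\eta^r$. So we may assume that $S$ is minimal.

If $S$ is not of general type, all the numbers $K^2$, $\beta_k\beta_l$ vanish, and \eqref{Z} is a multiple of $A^{\chi_S}$. Otherwise the basic
classes are $0$ and $K$, with invariants $1$ and $(-1)^{\chi_S}$. By \eqref{answer},
\[
\mathsf Z_{S,c_1}=A^{\chi_S}\sum_{\ell K\equiv c_1}\Bigl(\frac{\Theta_\ell}{\eta^r}\Bigr)^{-K^2}\Phi_\ell,\qquad
\Phi_\ell=\sum_{\|I\|\equiv\ell}(-1)^{\chi_S|I|}\Bigl(\frac{V_I}{\sum_{\|J\|\equiv\ell}V_J}\Bigr)^{-K^2}.
\]
We have to show that $\Phi_\ell$ is a meromorphic Jacobi form of weight and index zero.

Let $\Lambda=\Z+r\tau\Z$. For $n\in\Z$ and $z=e^{2\pi\ii s}$ put
\[
\vartheta_0(s)=q^{r/8}(q^r;q^r)_\infty z^{-1/2}\theta(z),\qquad \vartheta_n(s)=q^{n^2/2r}z^{n/r}\vartheta_0(s+n\tau).
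\]
These are theta functions with rational characteristics. Choose a congruence subgroup $\Gamma\subset\Gamma(2r)$ on which they have
a common automorphy factor, and likewise for the $\Theta_\ell$. Write $z_k=e^{2\pi\ii s_k}$ and $s_0=-r\sigma/2$. Equation \eqref{BAE} becomes
\begin{equation}\label{BAE2}
\vartheta_0(s_k+s_0)\,\vartheta_k(s_k-s_0)=\vartheta_0(s_k-s_0)\,\vartheta_k(s_k+s_0).
\end{equation}
Call a solution $(s_k)$ admissible if $s_k+s_{r-k}\in\Lambda$ for all $k$, and $s_{r/2}\in\frac12+\Lambda$ when $r$ is even.
By \eqref{gfac} and \eqref{z0}, our roots are admissible and $\prod z_k=(-1)^{r-1}$.

Let $n_i=0$ for $i\in I$ and $n_i=i$ otherwise. Collecting the powers of $q$, $y$ and $z_k$, we see that for $\|I\|\equiv\ell$ the $V_I$ are
proportional to
\[
U_I=(-1)^{|I|+(r-1)\lfloor\|I\|/r\rfloor}\prod_{i<j}\vartheta_{n_j-n_i}(s_j-s_i).
\]
We claim that $\Phi_\ell$, computed from the $U_I$, is the same for all admissible solutions. A shift of one $s_i$ by $\Lambda$
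multiplies all $U_I$ with $\|I\|\equiv\ell$ by the same factor. Modulo $\Lambda$, the other root of \eqref{BAE2} is $-s_k-k\tau$.
So it remains to consider, for $k<k'=r-k$, the substitution
\[
(s_k,s_{k'})\mapsto(s_{k'}+k'\tau,\ s_k-k'\tau).
\]
The function $\gamma(s)=e^{\pi\ii s^2/r\tau}\vartheta_0(s)$ is odd, and $\gamma(s+r\tau)=-\gamma(s)$. Up to a factor independent of $I$,
the product in $U_I$ is $\prod_{i<j}\gamma(\hat s_j-\hat s_i)$, where $\hat s_i=s_i+n_i\tau$.

If $I$ contains exactly one of $k,k'$, the substitution exchanges $\hat s_k$ and $\hat s_{k'}$, up to an even number of shifts by $\pm r\tau$.
Otherwise it produces the points for $I\triangle\{k,k'\}$, exchanged, with one such shift. So, up to a common factor, $U_I$ goes to $-U_I$ in the first
case and to $-U_{I\triangle\{k,k'\}}$ in the second. The class of $\|I\|$ and the parity of $|I|$ are preserved. This proves the claim.

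Thus $\Phi_\ell$ is a single-valued meromorphic function of $(\tau,\sigma)$. An element of $\Gamma$ with bottom row $(c,d)$, acting by
$s_i\mapsto s_i/(c\tau+d)$, takes admissible solutions to admissible solutions and preserves the ratios $U_I/U_J$. So does a shift of $\sigma$ by
$2\Z+2\tau\Z$. Hence $\Phi_\ell$ is invariant. The ratios $U_I/U_J$, and the ratio of the two sides of \eqref{BAE2}, are quotients of holomorphic
Jacobi forms. So they are rational functions on an abelian scheme over the modular curve. It follows that $\Phi_\ell$ is algebraic, and hence
meromorphic at the cusps.

Finally, for small $q$ the function $\Phi_\ell$ is regular at $y=1$, so it restricts to a modular function. At $y=1$ the series $A$ has weight $-6$, and
$K^2/2-6\chi_S=-e(S)/2$.
\end{proof}

\appendix
\section{An identity for the Bethe roots}

This identity removes the square root in the proof of Theorem \ref{main}.

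\begin{prop}\label{identity}
For every $k$,
\[
q^{k(k-1)/2}(-z_k)^k\rho_k^{\,r-2}
=\prod_{l\ne k}\frac{\theta(z_k/z_l)\,\theta(z_l'/z_k)}{\theta(z_k'/z_l)\,\theta(z_l'/z_k')}.
\]
\end{prop}
\begin{proof}
By \eqref{rho}, $g_l(z_k)=\rho_k\,g_{l-k}(z_k')$ for every $l$. For $l<k$, \eqref{grel} gives $g_{l-k}(z_k')=-q^lz_k\,g_{l-k+r}(z_k')$.
Multiplying over $l\ne k$, we obtain
\[
\prod_{l\ne k}g_l(z_k)=q^{k(k-1)/2}(-z_k)^{k-1}\rho_k^{\,r-2}\prod_{l\ne r-k}g_l(z_k').
\]
Substitute \eqref{gfac}. The constants cancel except for $c_k/c_{r-k}=-z_k$, and we find
\[
q^{k(k-1)/2}(-z_k)^k\rho_k^{\,r-2}
=\prod_{l\ne k}\frac{\theta(z_k/z_l)}{\theta(z_l'/z_k')}\prod_{l\ne r-k}\frac{\theta(z_l'/z_k)}{\theta(z_k'/z_l)} .
\]
The last ratio equals $1$ for $l=k$. It also equals $1$ for $l=r-k$, since $z_kz_{r-k}=1$ and $\theta(q^r/z)=\theta(z)$.
So the last product may be taken over $l\ne k$.
\end{proof}

\end{document}
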